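# Exact Bipartite Matching Is Subquadratic Whenever Closest Pair Is

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce exact maximum matching in an implicitly given bipartite graph to the task of detecting one edge between two sets of vertices. When edges join nearby points, that task is Closest Pair (CP). There are two results.

- If an edge between two sets of $s$ vertices can be detected in time $s^{2-\phi}$, then a maximum matching can be computed in time $n^{2-\Omega(\phi^2)}$. Nothing else is assumed about the graph, except that single pairs can be tested for adjacency.
- The *exact* Earth Mover's Distance (EMD) in $\{0,1\}^{c\log n}$ can be computed in time $n^{2-1/\tilde O(c^2)}$. The exponent can be bounded away from $2$ uniformly in $c$ if and only if the Orthogonal Vectors conjecture is false.

We build on the implicit multiplicative weights method of Beretta, Cohen-Addad, Jayaram and Waingarten, which samples close pairs where they are plentiful and lists them with CP where they are rare. We turn this principle into an online data structure. We then give an exact matching algorithm that sees the graph only through that structure.

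## 1 Introduction

Many bipartite graphs are specified by a rule instead of a list of edges. The vertices are two sets $A,B$ of $n$ objects, and $a$ is adjacent to $b$ when the two are close, orthogonal, or otherwise compatible. The input has size about $n$, while the graph may have $n^2$ edges. Writing the graph down and running an almost-linear flow algorithm [CKLPPS22] gives a maximum matching in time $n^{2+o(1)}$.

For many rules, an algorithm can decide in subquadratic time whether there is *any* edge. Examples include Orthogonal Vectors (OV) and Hamming CP in dimension $O(\log n)$ [AWY15, AW15, ACW16]. Such an algorithm is necessary for subquadratic matching, since a maximum matching is nonempty exactly when an edge exists.

**The Data Structure and Compression Approaches.** Two general methods compute exact matchings without listing the edges. The first runs Hopcroft–Karp with a neighbor-search structure. With time $T$ per operation it takes $O(n^{1.5}T)$ time [EIK01], so it needs $T$ below $\sqrt n$. The second covers the graph by bicliques and runs a flow algorithm on the cover [FM95, CCCK24], so it needs a small cover. A fast detection algorithm provides neither.

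Beretta, Cohen-Addad, Jayaram and Waingarten [BCJW25] showed that detection does suffice for *approximation*: they reduce $(1+O(\varepsilon))$-approximate EMD to $(1+\varepsilon)$-approximate CP. Their number of rounds is polynomial in $1/\varepsilon$, so the reduction does not reach exact solutions. This leaves the following question.

> *Does a truly subquadratic algorithm for detecting one edge always yield a truly subquadratic algorithm for exact maximum matching?*

We show that it does.

**Theorem 1** (Main Theorem, informal version of Theorem 5.4). *If an edge between any two sets of $s$ vertices can be detected in time $O(s^{2-\phi})$, then a maximum matching and a minimum vertex cover can be computed in time $\tilde O(n^{2-\phi^2/128})$, with high probability.*

For a cost function $\mathrm{cost}:A\times B\to\{0,\dots,C\}$, CP asks for the minimum cost between two given subsets. EMD is the minimum total cost of a perfect matching. A bottleneck matching is a perfect matching whose largest cost is as small as possible.

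**Corollary 2.** *Suppose costs can be evaluated in constant time and CP on sets of size $s$ takes time $O(s^{2-\phi})$. Then exact EMD takes time $\tilde O(C^3n^{2-\phi^2/128})$, and exact bottleneck matching takes time $\tilde O(n^{2-\phi^2/128}\log (C+2))$.*

**Corollary 3.** *Fix $c\ge2$, and let $A,B$ be multisets of $n$ points of $\{0,1\}^{c\log n}$. Their exact Hamming EMD can be computed in randomized time $n^{2-1/O(c^2\log^6c)}$. A maximum matching of orthogonal pairs can be computed in randomized time $n^{2-1/O(\log^2c)}$.*

To our knowledge, this is the first algorithm for exact Hamming EMD that is truly subquadratic for every $c$.

Call a problem *uniformly subquadratic* if, for some $\delta>0$ and every $c$, it has a randomized $O(n^{2-\delta})$-time algorithm in dimension $c\log n$. The OV conjecture says that OV is not uniformly subquadratic. Rohatgi [Roh19] showed that the conjecture implies hardness of exact Euclidean EMD. In Hamming space we obtain an equivalence.

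**Corollary 4.** *Either all or none of the following are uniformly subquadratic: OV, maximum matching of orthogonal pairs, and exact Hamming EMD.*

Our reduction has two limitations. The saving in the exponent is quadratic in $\phi$. The bound for EMD is polynomial in $C$, so it does not cover Euclidean costs of high precision.

### 1.1 High-Level Overview and Conceptual Contribution

The idea we take from [BCJW25] is to run multiplicative weights update (MWU) while storing only per-vertex information. The pairs that matter are either numerous enough to be found by sampling, or few enough to be listed with CP. In [BCJW25] this choice is made a polylogarithmic number of times, each time for the whole instance. An exact algorithm must follow long augmenting paths, where each step depends on the previous one. We bridge this gap in three steps.

1. **Making the choice online.** Suppose one side of an $s\times s$ block only loses vertices. A vertex with many remaining neighbors can find one by sampling, and this stays true for many deletions. So we can notice well in advance which vertices are running out of neighbors, and list their edges in batches. Processing the block takes time $\tilde O(s^{2-\phi/8})$ (Lemma 6.1).

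2. **Bounding the total area.** This saving is useful only if the blocks we process are large and have total area $\tilde O(n^2)$. The area counts non-edges as well as edges. We give an MWU routine with this property in which every block has side at least $W=n^{\phi/16}$ (Lemma 5.2).

3. **Paying for large blocks.** Using only large blocks causes an additive loss of at most $W$ in the size of the matching. We find the last $W$ augmenting paths one at a time.

## 2 Technical Overview

**The acyclic case.** Suppose the residual digraph is acyclic and its nodes are in topological order. The steps of any path then have total displacement $O(n)$ in that order. We search for paths with a budget of $\tilde O(n)$. A step of displacement about $w\ge W$ rounds the remaining budget down to a multiple of $w$.

Such steps lie in $O(n/w)$ blocks of side $w$, and each block is processed once for each of $\tilde O(n/w)$ budget values. The area at each scale is therefore $\tilde O(n^2)$. MWU lengths on the nodes, paid from the same budget, keep the paths from piling up.

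**Cycles.** In a general digraph, paths may move backward many times. We compute an order together with a hierarchy of clusters, such that each backward arc stays inside a cluster. A cluster either has few nodes that are responsible for backward arcs, or those nodes are so well connected that a path can jump between them. We represent the jumps by artificial stars, and later replace them by real paths. The hierarchy is built from the bottom up, using the same MWU routine.

**Comparison with combinatorial flow algorithms.** This architecture is adapted from recent near-quadratic flow algorithms.

- Charging an arc for its displacement comes from decremental shortest paths [PW20] and weighted push-relabel [BBST24].
- Hierarchies with low-capacity stars, and rerouting through them, come from [BBLST25].
- Computing matchings by MWU [GK07] over decremental shortest paths follows [CK24].
- The mixing game in Section 7 is the directed cut-matching game [KRV09, Lou10], with the usual device of fake edges.

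Those flow algorithms read every edge. What is new here is the online use of a detection algorithm, and a version of the framework that accesses the graph only in this way. We prove all the parts we need.

## 3 Related Work

**Matching and transport.** Maximum matching in explicit graphs takes almost-linear time in the bipartite case [CKLPPS22], and a recent preprint extends this to general graphs [OAI26]. Geometric spanners give subquadratic *approximations* of transport distances [AZ23, APSZ26]. Blikstad, van den Brand, Efron, Mukhopadhyay and Nanongkai [BBEMN22] solve bipartite matching with $\tilde O(n)$ detection queries. Their queries can involve linearly many vertices, so that bound does not give subquadratic time.

**Reductions to detection.** Listing witnesses by running a detection algorithm on small tiles is a technique of Vassilevska Williams and Williams [VW18]. Dell and Lapinskas [DL18] reduce approximate edge counting to detection in the access model used here. Chen and Williams [CW19] show that several problems asking for a single pair are equivalent to OV. Corollary 4 adds two problems whose solutions consist of up to $n$ interacting pairs.

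## 4 Preliminaries

**Notation.** The graph is $G=(A\cup B,E)$ with $|A|=|B|=n$, and $n$ is sufficiently large. The notation $\tilde O$ hides powers of $\log n$. Testing whether a pair is an edge takes constant time. Fix $\phi\in(0,1]$.

**Definition 4.1** (Detector). A *$\phi$-detector* receives an integer $s\ge n^{\phi/128}$ and sets $A'\subseteq A$, $B'\subseteq B$ of size at most $s$. In time $O(s^{2-\phi})$ it decides whether $E$ meets $A'\times B'$, and it is correct with probability at least $2/3$.

We repeat each call $O(\log n)$ times and condition on all majority answers being correct. If pair tests and detection are slower by some factor, our running times grow by that factor.

**The residual digraph.** Given a matching $M$, let $D$ be the digraph whose node set $V$ has one node for each edge of $M$ and one *free* node for each unmatched vertex. A node $x$ contains a vertex $a_x\in A$, a vertex $b_x\in B$, or both. There is an arc $x\to y$ when $a_xb_y\in E$.

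Paths from free $A$-nodes to free $B$-nodes are the augmenting paths of $M$. The maximum number $F$ of node-disjoint augmenting paths equals the amount by which $M$ falls short of maximum.

**Parameters.** We set
$$W=\lceil n^{\phi/16}\rceil,\qquad L=\lceil\log_2 2n\rceil+1,\qquad \Lambda=\lceil3\log_2n\rceil,\qquad r=\Theta(\log^2n),$$
$$\beta=\frac1{200r},\qquad \Delta=8r\Lambda L,\qquad K=\Big\lceil\frac{40\Delta\ln 2n}{\beta}\Big\rceil .$$
The integer $r$ is fixed by Lemma 7.1. All of $L,\Lambda,r,1/\beta,\Delta,K$ are polylogarithmic.

## 5 Computing a Maximum Matching via Multiplicative Weights Update

**Definition 5.1** (Hierarchy). A hierarchy of height $i\le L$ consists of an ordering of $V$ and a level in $\{1,\dots,i+1\}$ for each node. Nodes of level $i+1$ are *top nodes*. For each $j\le i$, the nodes of level at most $j$ are partitioned into *level-$j$ clusters*, subject to the following conditions.

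1. Each cluster is contiguous in the ordering.
2. Every arc between two different level-$j$ clusters goes forward in the ordering.
3. Each cluster is labelled *linked* or *small*. For a level-$j$ cluster $C$, let $T(C)$ be its nodes of level exactly $j$. If $C$ is small, then $|T(C)|<W$.

To restrict a hierarchy to $X\subseteq V$, we restrict the ordering and intersect each cluster with $X$. The three conditions are preserved.

The *shortcut graph* $X^+$ is $D[X]$ with a star added for each linked cluster $C$ of the restricted hierarchy. The star has a center $z_C$, two *ports* $v^{\rm in},v^{\rm out}$ for each $v\in T(C)$, and arcs
$$v\to v^{\rm in}\to z_C\to v^{\rm out}\to v .$$
Nodes of $D$ are called *real*. A flow or a collection of paths has *congestion* $\rho$ if each real node carries at most $\rho K$ and each port carries at most $\rho$. Centers are unconstrained.

The next two lemmas are proved in Sections 6 and 7. Their guarantees hold with high probability.

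**Lemma 5.2** (Route). *Fix a hierarchy and a set $X\subseteq V$ with $|X|\ge W$ that contains $k$ top nodes. Place at most $\Delta|X|$ source tokens and at most $\Delta|X|$ sink tokens on nodes of $X$. In time $\tilde O(|X|^2/W^{\phi/8})$ we can compute the following.*

*(a) A collection of $p$ paths in $X^+$, of congestion $\Lambda$, that pair distinct source tokens with distinct sink tokens.*

*(b) A partition $X=X_1\cup Z\cup X_2$ such that no arc of $D$ goes from $X_1$ to $X_2$, no unpaired source token lies in $X_2$, no unpaired sink token lies in $X_1$, and*
$$|Z|\le\frac{W+k+2p}{K}.$$

**Lemma 5.3** (Building a hierarchy). *In time $\tilde O(n^2/W^{\phi/8})$ we can compute a hierarchy with no top nodes and a set $H$ of $\tilde O(n)$ arcs of $D$ with the following property. Take any $p$ paths of congestion $\Lambda$ in $V^+$ from free $A$-nodes to free $B$-nodes. Then $H$, together with the arcs of $D$ on these paths, contains at least $p/(3K\Lambda)$ node-disjoint augmenting paths.*

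### 5.1 Proof of the Main Theorem

**Theorem 5.4** (Main Theorem, formal). *Given pair tests and a $\phi$-detector for $G$, a maximum matching and a minimum vertex cover can be computed, with high probability, in time $\tilde O(n^{2-\phi^2/128})$.*

> **Algorithm** MaximumMatching
>
> 1. Start with $M=\emptyset$ and repeat $O(K\Lambda\log n)$ times:
>    - Apply Lemma 5.3 to the residual digraph of $M$.
>    - Run Route on $V$, with a source token on each free $A$-node and a sink token on each free $B$-node.
>    - Form the explicit graph consisting of $M$, $H$, and the edges of $G$ on the returned paths. Replace $M$ by a maximum matching of this graph.
> 2. While a graph search finds an augmenting path, augment along it.

*Proof.* Consider an iteration of Step 1 with $F\ge W$, and fix $F$ node-disjoint augmenting paths. By Lemma 5.2(b), each of them starts at a paired token, ends at a paired token, or meets $Z$. Since $k=0$ and $K\ge2$,
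$$F\le2p+\frac{W+2p}{K}\le 3p+\frac F2 .$$
Thus $p\ge F/6$. By Lemma 5.3, the iteration enlarges $M$ by at least $F/(18K\Lambda)$. So $F<W$ when Step 1 ends.

The congestion bound shows that the explicit graph has $\tilde O(n)$ edges, so Hopcroft–Karp [HK73] solves it in time $\tilde O(n^{3/2})$. Step 1 therefore takes time $\tilde O(n^2/W^{\phi/8})$.

Step 2 performs at most $W$ searches. A search repeatedly asks for an unvisited out-neighbor of a visited node, so it takes time $\tilde O(n^{2-\phi/8})$ by Lemma 6.1 below. The last search yields a minimum vertex cover by König's construction. The total time is
$$\tilde O\big(n^2/W^{\phi/8}+Wn^{2-\phi/8}\big)=\tilde O\big(n^{2-\phi^2/128}\big).\qquad\square$$

## 6 Routing via Edge Detection

### 6.1 From Edge Detection to Online Neighbor Retrieval

**Lemma 6.1.** *Let $s\ge W$, and let $A'\subseteq A$ and $B'\subseteq B$ have size at most $s$. Initially every vertex of $B'$ is live. There is a data structure with two operations:*

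- *Delete$(b)$ makes $b$ no longer live.*
- *Find$(a)$ returns a live neighbor of $a\in A'$, or reports that there is none.*

*Consider any adaptive sequence of polynomially many operations. With high probability, the total time is $\tilde O(s^{2-\phi/8})$, plus $\tilde O(s^{3/8})$ for each successful Find and $O(1)$ for each unsuccessful one.*

*Proof.* Let $q=\lceil s^{5/8}\rceil$ and $t=\lceil s^{1/8}\rceil\ge n^{\phi/128}$. Start a new *epoch* after every $q$ deletions, so there are $O(s^{3/8})$ epochs. Initially all vertices of $A'$ are *unlisted*.

At the start of an epoch, estimate the number of live neighbors of each unlisted $a$ from $O((s/q)\log n)$ fresh uniform samples of $B'$. By Chernoff bounds, we can select a set $U$ that contains every unlisted vertex with fewer than $2q$ live neighbors, and no vertex with more than $4q$.

Split $U$ and the live vertices into groups of size at most $t$. Call the detector on each pair of groups, and test all pairs of vertices in those for which it reports an edge. This gives the complete list of live neighbors of each vertex of $U$. These vertices are *listed* from now on.

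For a listed $a$, Find discards deleted entries from the front of its list and returns the first remaining entry, if any. An unlisted $a$ has at least $q$ live neighbors throughout the epoch. For such a vertex, Find obtains one from $O((s/q)\log n)=\tilde O(s^{3/8})$ fresh samples. Since all samples are fresh, adaptivity does not affect these guarantees.

It remains to add up the other costs.

- The estimates take time $\tilde O(s\cdot s^{3/8}\cdot s^{3/8})=\tilde O(s^{7/4})$.
- Each vertex enters $U$ at most once. Hence there are $O(s^2/t^2+s^{3/8}\cdot s/t)=O(s^2/t^2)$ detector calls, taking time $\tilde O(s^2/t^\phi)=\tilde O(s^{2-\phi/8})$.
- The lists contain at most $4qs$ edges in total. So at most $4qs$ calls report an edge, and the exhaustive tests take time $O(qst^2)=O(s^{15/8})$. This also pays for discarding entries. $\square$

Applied to the vertices $a_x$ and $b_y$, the lemma finds live out-neighbors between any two sets of at most $s$ nodes of $D$.

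### 6.2 From Neighbor Retrieval to Paths

The rest of this section proves Lemma 5.2. Let $\tau(v)\in\{1,\dots,|X|\}$ be the position of $v$ in the ordering of $X$. Let $h$ be the smallest multiple of $W$ with $h\ge36KL|X|$.

The *load* of a node is the number of paths found so far that use it. Define lengths by
$$\ell(v)=W\cdot2^{\lfloor \mathrm{load}(v)/K\rfloor}\ \text{ for real nodes},\qquad \ell(v)=W\cdot2^{\mathrm{load}(v)}\ \text{ for ports},$$
and give centers length $0$.

The *scales* are $w=W,2W,4W,\dots$, up to the first one that is at least $|X|$. At scale $w$, divide $X$ into consecutive *blocks* of $w$ nodes, the last possibly shorter.

A *state* is a pair $(x,\lambda)$, where $x$ is a node of $X^+$ and the budget $\lambda\in[0,h]$ is a multiple of $W$. Put $\lambda'=\lambda-\ell(x)$. If $\lambda'<0$, the state has no moves. Otherwise, the state is *accepting* if $x$ holds an unpaired sink token, and it has the following moves.

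- For a star arc $x\to y$, move to $(y,\lambda')$.
- For a scale $w$ and an arc $x\to y$ of $D[X]$ whose ends lie in equal or adjacent blocks at that scale, move to $(y,\,w\lfloor\lambda'/w\rfloor)$.

The graph of moves is acyclic, because the budget decreases at every node other than a center.

> **Algorithm** Route
>
> For each source token in turn, say on node $x$:
>
> 1. Search depth-first from $(x,h)$ until an accepting state is reached. Whenever the search backtracks from a state, mark it *dead* permanently. Never enter a dead state.
> 2. If the search succeeds, erase the loops of the walk it found, output the resulting path, and pair the two tokens. Increase the load of each node on the path by one.

For each state we keep a pointer into its list of star arcs, and advance it past arcs that have failed.

Arcs of $D$ are handled by Lemma 6.1. We keep one structure for each scale $w$, each ordered pair $I,J$ of equal or adjacent blocks, and each multiple $\mu\le h$ of $w$. Its live nodes are those $y\in J$ for which $(y,\mu)$ is not dead. To try its moves along arcs of $D$, a state calls Find on each of the $O(\log n)$ relevant structures until that structure has nothing left to return.

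Call a state *hopeless* if no sequence of moves leads from it to an accepting state. Lowering the budget, increasing lengths and removing sink tokens all preserve hopelessness. By induction, dead states are always hopeless, and the star arcs passed by a pointer always lead to hopeless states. In particular:

$$\text{if a source token on } x \text{ is left unpaired, then } (x,h) \text{ is hopeless at the end.}\tag{1}$$

**Claim 6.2.** *Route runs in time $\tilde O(|X|^2/W^{\phi/8})$.*

*Proof.* The graph $X^+$ has $O(|X|)$ nodes and star arcs, since each node lies in at most one set $T(C)$. Every visit to a state either kills it or belongs to a successful walk, and such a walk has $O(h/W)$ states. So there are $O((|X|+p)h/W)$ visits. Each accounts for $O(\log n)$ unsuccessful Finds and deletions. The pointers advance $O(|X|h/W)$ times in total.

At scale $w$ there are $O(|X|h/w^2)$ structures. A successful Find has one of two outcomes.

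- The returned state is killed, and its node is deleted from that structure. This happens at most $w$ times per structure.
- The move belongs to a successful walk. The scale-$w$ moves of one walk land on distinct multiples of $w$, so the walk contains $O(h/w)$ of them.

By Lemma 6.1, scale $w$ costs
$$\tilde O\Big(\frac{|X|h}{w^2}\big(w^{2-\phi/8}+w^{11/8}\big)+\frac{ph}{w}\,w^{3/8}\Big)=\tilde O\Big(\frac{(|X|+p)h}{W^{\phi/8}}\Big).$$
The claim follows because $h$ and $p$ are $\tilde O(|X|)$. $\square$

**Claim 6.3.** *The paths have congestion $\Lambda$, and the final lengths satisfy*
$$\sum_{v\text{ real}}\ell(v)+\frac1K\sum_{v\text{ port}}\ell(v)\le3W|X|+\frac{ph}{K}.$$

*Proof.* A node is used only while its length is at most $h$. So real nodes have load at most $K(\log_2h+1)\le K\Lambda$, and ports have load at most $\Lambda$.

Whenever a node is used, record its length at that moment. For a real node, summing a geometric series shows that the final value of $K\ell(v)$ is at most $KW$ plus its recorded lengths. For a port, the final value of $\ell(v)$ is $W$ plus its recorded lengths. Each path records at most $h$ in total, and there are at most $2|X|$ ports. Sum over all nodes and divide by $K$. $\square$

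This proves part (a).

### 6.3 From Lengths to a Small Cut

For $v\in X$, let $C(v)$ be the cluster with $v\in T(C(v))$. For a top node, let $C(v)=X$. Using the final lengths, define
$$\ell^*(v)=\ell(v)+\begin{cases}\big(\ell(v^{\rm in})+\ell(v^{\rm out})\big)/K&\text{if $v$ belongs to a star},\\[2pt] 8\,|C(v)|&\text{otherwise.}\end{cases}$$
The sizes of all clusters sum to at most $L|X|$, and a small cluster has $|T(C)|<W$. So Claim 6.3 gives
$$\sum_{v\in X}\ell^*(v)\le11LW|X|+8k|X|+\frac{ph}{K}.\tag{2}$$

**Claim 6.4.** *Every path $P$ of $D[X]$ from an unpaired source token to an unpaired sink token satisfies $\sum_{v\in P}\ell^*(v)>h/2$.*

*Proof.* Process the linked clusters one at a time, modifying the path as follows. Suppose the current path contains more than $2K$ nodes of $T(C)$. Among the first $K$ of them, choose $u$ minimizing $\ell(u^{\rm in})$. Among the last $K$, choose $v$ minimizing $\ell(v^{\rm out})$. Replace the part between $u$ and $v$ by a *jump* through the star of $C$.

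The resulting path $P'$ has at most $2K$ nodes in $T(C)$ for every linked $C$. Each chosen port is no longer than the average of its $K$ candidates, and the sets $T(C)$ are disjoint. So the total length of the ports of $P'$ is at most the sum over $P$ of the port terms in $\ell^*$.

We next bound how far $P'$ moves backward. Consider a backward arc, and let $v$ be an endpoint whose level $j$ is the larger of the two. If $v$ is a top node, the arc moves back by at most $|X|=|C(v)|$. Otherwise, condition 2 puts both ends in the same level-$j$ cluster, which is $C(v)$. By condition 1, the arc again moves back by at most $|C(v)|$. The same bound holds for a jump.

Each node is an endpoint of at most two steps. So the total backward displacement is at most $2\sum_{v}|C(v)|$, where the sum is over the real nodes of $P'$. The total absolute displacement is therefore at most $|X|+4\sum_v|C(v)|$.

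Now follow $P'$ by moves. For an arc $x\to y$ of $D$, use the smallest scale $w\ge|\tau(x)-\tau(y)|$. Rounding loses at most $w-W\le2|\tau(x)-\tau(y)|$ from the budget. The total rounding loss is thus at most
$$2|X|+8\sum_v|C(v)| .$$
Nodes that belong to stars contribute at most $8\cdot2K\cdot L|X|$ to this expression. The contributions of the other nodes are included in $\ell^*$. Hence following $P'$ uses a budget of at most
$$\sum_{v\in P}\ell^*(v)+18KL|X|\ \le\ \sum_{v\in P}\ell^*(v)+\frac h2 .$$
If the claim failed, these moves would reach an accepting state from budget $h$, contradicting (1). $\square$

*Proof of Lemma 5.2(b).* Let $\mathrm{dist}(v)$ be the least $\ell^*$-length of a path in $D[X]$ from an unpaired source token to $v$, counting both ends.

We compute these values by Dijkstra's algorithm. Because the lengths are on nodes, the distance of a node is determined as soon as it is discovered. The algorithm therefore only needs to find undiscovered out-neighbors. One structure from Lemma 6.1 does this in time $\tilde O(|X|^{2-\phi/8})$.

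For $\theta\in(0,h/2]$, let
$$X_1=\{v:\mathrm{dist}(v)<\theta\},\qquad X_2=\{v:\mathrm{dist}(v)-\ell^*(v)\ge\theta\},$$
and let $Z$ contain the remaining nodes. An arc $u\to v$ implies $\mathrm{dist}(v)-\ell^*(v)\le\mathrm{dist}(u)$, so no arc goes from $X_1$ to $X_2$. No unpaired source token lies in $X_2$. By Claim 6.4, no unpaired sink token lies in $X_1$.

A node $v$ belongs to $Z$ for a set of thresholds of measure at most $\ell^*(v)$. We find the best threshold by sorting. By (2) and $h\ge36KL|X|$, it satisfies
$$|Z|\le\frac2h\sum_{v\in X}\ell^*(v)\le\frac{W+k+2p}{K}.\qquad\square$$

## 7 Designing the Hierarchy

This section proves Lemma 5.3.

### 7.1 A Mixing Game

Consider a game on an even number $N\le2n\Delta$ of tokens. In round $t=1,\dots,r$, we divide the tokens into two equal halves. An opponent then chooses a permutation $\pi_t$ that maps each half onto the other. We call the pairs $(v,\pi_t(v))$ the *edges* of round $t$.

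The game defines a random walk: at step $t$, it stays at its current token $v$ or moves to $\pi_t(v)$, each with probability $1/2$. Let $P_t(u,v)$ be the probability that the walk from $u$ is at $v$ after $t$ steps. The matrix $P_t$ is doubly stochastic.

**Lemma 7.1** ([KRV09, Lou10]). *For some $r=\Theta(\log^2n)$, we can choose the halves in time $\tilde O(N)$ so that, with high probability, every entry of $P_r$ is at most $1.1/N$.*

*Proof.* Let $p_v$ be column $v$ of the current matrix, and let $\Psi=\sum_v\|p_v-\mathbf 1/N\|_2^2$. A round with permutation $\pi$ replaces $p_{\pi(v)}$ by $(p_v+p_{\pi(v)})/2$. This decreases $\Psi$ by $\frac14\sum_v\|p_v-p_{\pi(v)}\|_2^2$.

Draw a uniform sign vector $g$, and compute all values $x_v=\langle g,p_v\rangle$ by applying the earlier rounds to $g$. Divide the tokens at a median $m$ of these values, and let $\bar x=\langle g,\mathbf 1/N\rangle$ be their mean. Whatever the opponent chooses,
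$$\sum_v(x_v-x_{\pi(v)})^2\ \ge\ \sum_v(x_v-m)^2\ \ge\ \sum_v(x_v-\bar x)^2 .$$
The last sum has expectation $\Psi$ and never exceeds $N\Psi$.

By Hoeffding's inequality, with probability at least $1-1/(2N)$ all pairs satisfy $(x_u-x_v)^2\le O(\log n)\|p_u-p_v\|_2^2$. The expected decrease of $\Psi$ is therefore $\Omega(\Psi/\log n)$. Initially $\Psi\le N$. After $O(\log^2n)$ rounds, Markov's inequality gives $\Psi\le(0.1/N)^2$ with high probability. $\square$

**Lemma 7.2.** *Suppose the conclusion of Lemma 7.1 holds, and at most $2\beta N$ edges of each round are declared fake. In time $\tilde O(N)$ we can find at least $0.9N$ "good" tokens with the following property. Any balanced demand in which each good token sends at most $1$ and receives at most $1$ can be routed on the non-fake edges, with at most $2$ units on each edge.*

*Proof.* Let $P'(u,v)\le P_r(u,v)$ be the probability of walking from $u$ to $v$ without using a fake edge. Call a token good if its row sum and its column sum in $P'$ are both at least $0.9$. These sums can be computed in time $O(rN)$.

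If one unit of mass starts at every token, then each edge carries $1/2$. So the entries of $P_r-P'$ sum to at most $r\beta N$. At most $20r\beta N=N/10$ tokens are therefore not good.

For good tokens $u$ and $v$,
$$\sum_y\min\{P'(u,y),P'(y,v)\}\ \ge\ 0.9+0.9-\sum_y\max\{P'(u,y),P'(y,v)\}\ \ge\ 0.7 .$$
Send a unit from $u$ to $v$ through intermediate tokens $y$, in proportion to these minima. On each of the two legs, use the walks that avoid fake edges, in proportion to their probabilities.

Summed over the whole demand, the first legs use each walk with weight at most $1/0.7$ times its probability. The same holds for the second legs. Each edge thus carries at most $2\cdot\frac12\cdot\frac1{0.7}<2$. $\square$

### 7.2 Adding a Level

We start from the hierarchy of height $0$, in which every node is a top node. Given a hierarchy of height $i$, we run Split$(V)$. This procedure divides $V$ into an ordered list of *pieces* and a set of *promoted* nodes.

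> **Algorithm** Split$(X)$. Let $k$ be the number of top nodes in $X$.
>
> 1. If $k<W$, output $X$ as a small piece and return.
> 2. Place $\Delta$ tokens on each top node of $X$, and play the mixing game on these $N=\Delta k$ tokens. In each round, call Route on $X$ twice, once from each half to the other.
>    - If a call leaves more than $\beta N$ source tokens unpaired, abandon the game. Take its partition $X_1,Z,X_2$ and promote $Z$. Run Split$(X_2)$, then Split$(X_1)$, and return.
>    - Otherwise, pair the remaining tokens across the halves by arbitrary fake edges to obtain $\pi_t$.
> 3. After $r$ rounds, apply Lemma 7.2. The *core* of $X$ consists of the top nodes at least half of whose tokens are good. Promote the other top nodes, and output the rest of $X$ as a linked piece. Add to $H$ all arcs of $D$ on the paths of this game.

The new ordering lists the pieces in the order of output, each in its old internal order, followed by the promoted nodes. Promoted nodes receive level $i+2$, and all other nodes keep their levels. The pieces become the level-$(i+1)$ clusters. Each older cluster is replaced by its intersections with the pieces, which inherit its label.

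**Claim 7.3.** *The result is a hierarchy of height $i+1$. If the old hierarchy has $k_0$ top nodes, the new one has at most $0.3k_0$. The construction takes time $\tilde O(n^2/W^{\phi/8})$.*

*Proof.* Conditions 1 and 3 follow directly from the construction. Every arc between different pieces goes forward, because $X_2$ is output before $X_1$ and no arc goes from $X_1$ to $X_2$. Inside a piece, the old ordering is unchanged. This gives condition 2 at all levels.

Suppose a game is abandoned. More than $\beta N$ source tokens and equally many sink tokens are unpaired, so each kind occupies more than $\beta k$ top nodes. By Lemma 5.2(b), each of $X_1$ and $X_2$ contains at most $(1-\beta)k$ top nodes. The recursion therefore has depth at most $2\ln(2n)/\beta$.

Since $W\le k$ and $p\le\Delta k/2$, we also have $|Z|\le2\Delta k/K$. The sets at one depth of the recursion are disjoint. So the cuts promote at most
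$$\frac{2\ln 2n}{\beta}\cdot\frac{2\Delta}{K}\cdot k_0\le\frac{k_0}{10}$$
nodes in total.

In a completed game, at most $N/10$ tokens are not good, so Step 3 promotes at most $k/5$ nodes. Completed games take place on disjoint sets, and so they promote at most $k_0/5$ nodes in total.

Finally, each depth of the recursion takes time $\tilde O(n^2/W^{\phi/8})$ by Lemma 5.2. $\square$

After at most $L$ levels, no top node remains. The congestion bound of Route gives $|H|=\tilde O(n)$.

### 7.3 Removing the Stars

*Proof of Lemma 5.3.* It remains to prove the stated property of $H$. Let $H'$ consist of $H$ and the arcs of $D$ on the $p$ given paths.

Let $H'_j$ be $H'$ together with one star for each core created at a level at most $j$. A node that has belonged to several cores has separate ports for each. Every star used by a call to Route is part of the star of a core. Consequently:

- The $p$ given paths form a flow of congestion $\Lambda$ in $H'_L$.
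- The paths of the completed games that created level $j$ lie in $H'_{j-1}$. Each game makes $2r$ calls, and different games use disjoint real nodes and ports. So together these paths have congestion $2r\Lambda$.

We show that a flow of congestion $\rho$ in $H'_j$ can be converted into a flow of congestion $(1+1/L)\rho$ in $H'_{j-1}$, with the same supplies and demands.

Consider the star of a level-$j$ core. Each core node sends at most $\rho$ into the star and receives at most $\rho$ from it, and the two totals agree. Spread these amounts evenly over the good tokens of the node, of which there are at least $\Delta/2$. By Lemma 7.2, the resulting demand can be routed with at most $4\rho/\Delta$ on each non-fake edge of the game.

Replace each such edge by the path that Route found for it. Doing this for all level-$j$ cores removes their stars and adds congestion at most
$$\frac{4\rho}{\Delta}\cdot2r\Lambda=\frac\rho L .$$

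After all levels are removed, we have a flow of value $p$ in $H'$ from free $A$-nodes to free $B$-nodes. Each node carries at most $(1+1/L)^LK\Lambda\le3K\Lambda$. Scale the flow down by this factor. By integrality of maximum flow, $H'$ contains at least $p/(3K\Lambda)$ node-disjoint augmenting paths. $\square$

## 8 From Matchings to the Earth Mover's Distance

We use the decomposition theorem of Kao, Lam, Sung and Ting. Write $\mathrm{mwm}(w)$ for the maximum weight of a matching under weights $w$.

**Fact 8.1** ([KLST01]). *Let $w$ assign integer weights in $[0,m]$ to the edges of a bipartite graph, where $m\ge1$. Let $Q$ be a minimum vertex cover of the edges of weight $m$, and put $w'(ab)=\max\{0,\ w(ab)-|\{a,b\}\cap Q|\}$. Then $\mathrm{mwm}(w)=|Q|+\mathrm{mwm}(w')$.*

*Proof of Corollary 2.* For bottleneck matching, binary search for the smallest $\theta$ such that the pairs of cost at most $\theta$ contain a perfect matching. CP is a detector for each of these graphs.

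For EMD, put $w(ab)=C+1-\mathrm{cost}(a,b)\ge1$. The maximum-weight matchings are then exactly the minimum-cost perfect matchings.

Start with $y=0$ on all vertices. For $m=C+1,C,\dots,1$, compute a minimum vertex cover of
$$E_m=\{ab:\ w(ab)-y_a-y_b\ge m\},$$
using the current $y$, and add $1$ to $y$ on the cover. By Fact 8.1, at the end we have $y_a+y_b\ge w(ab)$ for all pairs, and $\sum_vy_v=\mathrm{mwm}(w)$.

An optimal matching therefore uses only pairs with $w(ab)=y_a+y_b$, and every perfect matching of such pairs is optimal. These pairs form the graph $E_0$ defined by the final $y$, so one more call to Theorem 5.4 finds an optimal matching.

To detect an edge of $E_m$, group each side by its value of $y$ and run CP on each of the $O(C^2)$ pairs of groups. There are $O(C)$ calls to Theorem 5.4, which gives the stated bound. $\square$

*Proof of Corollary 3.* The detector is used only with sizes $s\ge n^{\phi/128}$. For these sizes the dimension is at most $c'\log s$, where $c'=128c/\phi$.

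In dimension $c'\log s$, Hamming CP takes randomized time $s^{2-1/O(\sqrt{c'}\log^{3/2}c')}$ [ACW16]. This is $O(s^{2-\phi})$ when $\phi$ is a sufficiently small constant multiple of $1/(c\log^3c)$. Apply Corollary 2 with $C=c\log n$.

In the same dimension, OV takes randomized time $s^{2-1/O(\log c')}$ [AWY15]. This allows $\phi=\Theta(1/\log c)$ in Theorem 5.4. $\square$

*Proof of Corollary 4.* Suppose OV is uniformly subquadratic. Chen and Williams [CW19] prove that maximum inner product between two sets of Boolean vectors is then uniformly subquadratic too. So is Hamming CP, through the map $x\mapsto(x,\bar x)$, where $\bar x$ is the bitwise complement.

Hence there is one $\phi>0$ for which both detectors exist in every dimension $c'\log s$. Theorem 5.4 and Corollary 2 then give exponents that do not depend on $c$.

Conversely, a maximum matching of orthogonal pairs decides OV. For EMD, recall that OV reduces to Hamming CP with a constant-factor increase in dimension [AW15]. We reduce CP to EMD with dummy points, following the idea of [Roh19].

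Given $A,B\subseteq\{0,1\}^d$, map each $a$ to $(a,\bar a,0^d)$ and each $b$ to $(b,\bar b,1^d)$. Add $n-1$ copies of $(0^{2d},1^d)$ to the first side and $n-1$ copies of $0^{3d}$ to the second.

A pair that includes a dummy point costs $d$, and an original pair costs $d+2\|a-b\|_1$. Every perfect matching contains an original pair, and any original pair can be the only one. The EMD is therefore
$$(2n-1)d+2\min_{a\in A,\,b\in B}\|a-b\|_1 ,$$
which determines the closest-pair distance. $\square$

## References

[ACW16] J. Alman, T. M. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.

[APSZ26] A. Andoni, M. Paez, K. Singal, T. Zhang. Fast geometric spanners via approximate nearest neighbor search. arXiv:2609.26934.

[AW15] J. Alman, R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.

[AWY15] A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.

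[AZ23] A. Andoni, H. Zhang. Sub-quadratic $(1+\varepsilon)$-approximate Euclidean spanners, with applications. FOCS 2023.

[BBEMN22] J. Blikstad, J. van den Brand, Y. Efron, S. Mukhopadhyay, D. Nanongkai. Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.

[BBLST25] A. Bernstein, J. Blikstad, J. Li, T. Saranurak, T.-W. Tu. Combinatorial maximum flow via weighted push-relabel on shortcut graphs. FOCS 2025.

[BBST24] A. Bernstein, J. Blikstad, T. Saranurak, T.-W. Tu. Maximum flow by augmenting paths in $n^{2+o(1)}$ time. FOCS 2024.

[BCJW25] L. Beretta, V. Cohen-Addad, R. Jayaram, E. Waingarten. Approximating high-dimensional Earth Mover's Distance as fast as closest pair. arXiv, August 2025.

[CCCK24] S. Cabello, S.-W. Cheng, O. Cheong, C. Knauer. Geometric matching and bottleneck problems. SoCG 2024.

[CK24] J. Chuzhoy, S. Khanna. Maximum bipartite matching in $n^{2+o(1)}$ time via a combinatorial algorithm. STOC 2024.

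[CKLPPS22] L. Chen, R. Kyng, Y. P. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

[CW19] L. Chen, R. Williams. An equivalence class for orthogonal vectors. SODA 2019.

[DL18] H. Dell, J. Lapinskas. Fine-grained reductions from approximate counting to decision. STOC 2018.

[EIK01] A. Efrat, A. Itai, M. J. Katz. Geometry helps in bottleneck matching and related problems. Algorithmica, 2001.

[FM95] T. Feder, R. Motwani. Clique partitions, graph compression and speeding-up algorithms. JCSS, 1995.

[GK07] N. Garg, J. Könemann. Faster and simpler algorithms for multicommodity flow and other fractional packing problems. SIAM J. Comput., 2007.

[HK73] J. Hopcroft, R. Karp. An $n^{5/2}$ algorithm for maximum matchings in bipartite graphs. SIAM J. Comput., 1973.

[KLST01] M.-Y. Kao, T.-W. Lam, W.-K. Sung, H.-F. Ting. A decomposition theorem for maximum weight bipartite matchings. SIAM J. Comput., 2001.

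[KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. J. ACM, 2009.

[Lou10] A. Louis. Cut-matching games on directed graphs. arXiv, 2010.

[OAI26] OpenAI. Almost-linear-time maximum-cardinality matching in general graphs. Preprint, September 2026.

[PW20] M. Probst Gutenberg, C. Wulff-Nilsen. Decremental SSSP in weighted digraphs: faster and against an adaptive adversary. SODA 2020.

[Roh19] D. Rohatgi. Conditional hardness of Earth Mover Distance. APPROX 2019.

[VW18] V. Vassilevska Williams, R. Williams. Subcubic equivalences between path, matrix, and triangle problems. J. ACM, 2018.
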